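# Deciding Equivalence of Normed Context-free Session Types with Recursive Type Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study type equivalence for context-free session types with recursive type operators of first-order kind. Such types translate into simple macro grammars, a class of deterministic order-two recursion schemes. We prove that language equivalence of simple macro grammars is decidable. The theorem subsumes the decidability of equivalence for deterministic pushdown automata and for HDT0L systems, and it settles language equivalence for second-order simple grammars. It follows that type equivalence is decidable for normed types, in which every session is able to terminate. There is no restriction on the number, nesting or use of parameters.

## 1 Introduction

Session types describe communication protocols, and there are two established ways of taking them beyond regular behaviour. Context-free session types add sequential composition $T;U$, and their equivalence reduces to that of simple grammars [1,17]. Nested session types add recursive definitions with parameters, and their equivalence reduces to that of deterministic pushdown automata [6].

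Costa et al. [4] combine sequential composition with the type-level functions of System $F^\mu_\omega$. They decide equivalence when recursion is confined to proper types. They conjecture that it remains decidable with unrestricted recursion, and they ask about intermediate kinds such as $*\Rightarrow *$. Xiao and Sun [18] have since proved that equivalence of higher-order recursion schemes is undecidable at order four. Recursion schemes can be written as types of $F^\mu_\omega$, so the conjecture fails in full generality.

This leaves open the most natural case, that of recursive operators from types to types. A session acts as a function on its continuation, so an operator on sessions is a recursion scheme of order two. To our knowledge, decidability was not known here even for operators with one parameter and sessions that can always terminate.

Two obstacles separate this problem from its first-order counterpart. First, proofs for pushdown automata use each new equation to eliminate a variable, which is impossible with an equation such as $x;y=y;x$. We instead represent terms as words in free groups and use compactness of systems of equations. Second, those proofs keep two computations close by replacing the parameters of one with derivatives of the other. With sequential composition, a parameter may be observable only inside a product, or not at all. We instead construct a simplified copy of the parameters and use it to choose which discrepancy to follow.

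Our contributions are the following.

- Language equivalence of simple macro grammars is decidable (Theorem 1).
- Type equivalence is decidable for normed context-free session types with first-order recursive operators, higher-order messages and duality (Theorem 2).
- Language equivalence is decidable for all second-order simple grammars (Corollary 1). Stirling [16] proved this for a subclass.

The result on types assumes that $\mathsf{End}$ occurs in tail position, and it does not cover quantifiers under recursion. We obtain no complexity bound.

Section 2 gives examples and Section 3 translates types into grammars. Section 4 stratifies equivalence into levels. Section 5 shows that certain sequences of decreasing levels are short, and Section 6 deduces a bound on finite levels. Section 7 gives the algorithm. Sections 8 and 9 discuss related and future work.

## 2 Motivation

Consider two operators on sessions.

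$$
\begin{aligned}
\mathsf{Dup}\langle\alpha\rangle&\doteq\&\{\mathsf{More}:\mathsf{Dup}\langle\alpha;\alpha\rangle,\ \mathsf{Done}:\alpha\}\\
\mathsf{Rep}\langle\alpha\rangle&\doteq\&\{\mathsf{More}:\mathsf{Rep}\langle\alpha;\alpha\rangle;\alpha,\ \mathsf{Done}:\mathsf{Skip}\}
\end{aligned}
$$

After $m$ selections of $\mathsf{More}$ and one of $\mathsf{Done}$, type $\mathsf{Dup}\langle ?\mathsf{Int}\rangle$ reads $2^m$ integers. Its traces are not context-free, so recursion at kind $*\Rightarrow *$ already exceeds pushdown automata. Type $\mathsf{Rep}\langle ?\mathsf{Int}\rangle$ reads $2^m-1$ integers, and in general $\mathsf{Dup}\langle T\rangle$ is equivalent to $\mathsf{Rep}\langle T\rangle;T$.

The first type keeps its pending work in a parameter, while the second keeps it in the continuation. A decision procedure must discover identities between words, like the one at work here. It must also relate two stacks of calls that grow and shrink at unrelated times.

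## 3 Types and Grammars

*Types.* We use kind $\mathsf t$ for functional types, kind $\mathsf s$ for sessions that may be followed by other sessions, and kind $\mathsf e$ for sessions that finish with $\mathsf{End}$. With $\sharp\in\{!,?\}$ and $\odot\in\{\oplus,\&\}$, types are given by

$$
\begin{aligned}
T::={}&\alpha\mid X\langle T_1,\dots,T_n\rangle\mid T\to T\mid\{\overline{l_i:T_i}\}\mid\langle\overline{l_i:T_i}\rangle\\
&\mid\mathsf{Skip}\mid\mathsf{End}\mid\sharp T\mid\odot\{\overline{l_i:T_i}\}\mid T;T\mid\mathsf{Dual}\,T.
\end{aligned}
$$

Types $\mathsf{Skip}$ and $\sharp T$ have kind $\mathsf s$, and $\mathsf{End}$ has kind $\mathsf e$. A choice has the common session kind of its branches. In $T;U$, type $T$ has kind $\mathsf s$ and the whole has the session kind of $U$. Operators are defined by a finite system of equations $X\langle\alpha_1,\dots,\alpha_n\rangle\doteq T$, with parameters and results of any of the three kinds. Equations are guarded: $T$ starts with a function, record, variant, message, choice or $\mathsf{End}$ constructor.

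Equivalence $\sim$ is bisimilarity in the transition system of [4]. One first unfolds operators, applies the monoid laws and pushes $\mathsf{Dual}$ inwards. The transitions are then as follows, with labels recording the constructor and the component.

- A functional constructor has a transition to each component.
- $\sharp T;U$ has a *payload* transition to $T$ and a second transition to $U$.
- $\odot\{\overline{l_i:T_i}\};U$ has a transition to each $T_i;U$.
- $\mathsf{End}$ and constructors without components have a transition to $\mathsf{Skip}$.

A system of equations is *normed* if every closed session type can reach $\mathsf{Skip}$ without payload transitions.

*Grammars.* A *simple macro grammar* has a finite ordered set of actions and finitely many nonterminals. By padding, all nonterminals have the same arity $n$. A *term* is a finite sequence of variables and *atoms* $A(t_1,\dots,t_n)$, where the $t_i$ are terms. For each nonterminal $A$ and action $b$ there is at most one rule $A(x_1,\dots,x_n)\xrightarrow{b}t$. It induces transitions

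$$A(u_1,\dots,u_n)\,r\xrightarrow{b}t[u_1/x_1,\dots,u_n/x_n]\,r.$$

The language $L(t)$ of a closed term consists of the words that lead from $t$ to the empty term $\varepsilon$.

To translate types, first eliminate $\mathsf{Dual}$ by giving each session operator and each session parameter a dual companion. Map $\mathsf{Skip}$ to $\varepsilon$ and sequential composition to concatenation. Each constructor becomes a nonterminal with one rule leading to each argument. Messages, $\mathsf{End}$ and functional constructors also have a rule leading to $\varepsilon$. An operator inherits the rules of the constructor that guards it. Write $\widehat T$ for the translation of $T$.

**Lemma 1.** *For closed types of a normed system, $T\sim U$ iff $L(\widehat T)=L(\widehat U)$.*

*Proof.* Every term reachable from a translation is a concatenation of translations, so its language is nonempty. On these terms, equality of languages is therefore bisimilarity. The pairs $(\widehat T_1\cdots\widehat T_m,\widehat U_1\cdots\widehat U_m)$ with $T_i\sim U_i$ form a bisimulation, which gives one direction.

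Conversely, the pairs of types with equal languages form a bisimulation. Only payload transitions need an argument, since the grammar retains the continuation. The continuations have the same language $Z$, by the other transition of the message. We can cancel $Z$ on the right, because a prefix-free language $Y$ is the set of prefix-minimal words whose residual in $YZ$ is $Z$. ∎

**Lemma 2.** *Language equivalence reduces to grammars in which every closed term has a nonempty language.*

*Proof.* Emptiness of $L(A(u_1,\dots,u_n))$ depends only on $A$ and on the set $I$ of indices with $L(u_i)=\emptyset$. It is computed by a least fixed point. Introduce a nonterminal $A_I$ for each nonempty case and annotate atoms accordingly. Delete the rules whose right-hand side is empty under $I$. Replace arguments with empty language by $\varepsilon$, since they are now never reached. Nonempty languages are preserved, and all closed terms are nonempty by induction. ∎

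From now on we fix such a grammar.

*Norms.* Let $\nu\in\mathbb N^n$. A path of an open term $t$ leads to $\varepsilon$ by actions, of cost $1$, and deletions of a leading variable $x_i$, of cost $\nu_i$. The *norm* $\|t\|_\nu$ is the least cost of a path.

Each path has cost $m_0+\sum m_i\nu_i$ for some vector $(m_0,\dots,m_n)$. By Dickson's lemma, $t$ has finitely many minimal vectors. They are computed by iterating the rules until the upward closures stabilise. Thus $\|t\|_\nu$ is a computable minimum of linear forms.

An optimal path has the same $m_0$ as some minimal vector. Hence we can compute a number $d_0$ that bounds, for all $\nu$, the number of actions in an optimal path of any right-hand side or any argument occurring in one.

## 4 Letters and Levels

We factor each term along its shortest path. Each factor, called a letter, stands for the quotient of an atom by its next derivative on that path.

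*Names.* Let $\mathcal A$ be the finite set of atoms occurring, at any depth, in right-hand sides. Given a nonterminal $A$, a *name* $w\in\mathcal A^*$ denotes an atom. The empty name denotes $A(x_1,\dots,x_n)$, and $wa$ denotes $a$ instantiated with the arguments of $w$.

Formally, let $t^w$ arise from $t$ by replacing each top-level atom $a$ with $wa$ and each top-level $x_i$ with $\arg_i(w)$, where

$$\arg_i(\varepsilon)=x_i,\qquad \arg_i(w\,B(t_1,\dots,t_n))=t_i^w.$$

Put $t_b(w)=t^w$, where $t$ is the right-hand side for action $b$ and the head of $w$. These are words over variables and names.

The *spine action* $\sigma_\nu(w)$ is the least $b$ minimising $\|t_b(w)\|_\nu$. The *expansion* of a word is obtained by repeatedly replacing a name $w$ with $[w]\,t_{\sigma_\nu(w)}(w)$, where $[w]$ is a new symbol. This terminates because norms decrease.

*Letter systems.* A *letter system* is a set of letters, each of which is either *opaque* or a *node*. A node $c$ has a head nonterminal and an *environment* of $n$ words of letters. It also has a node $cw$ for each name $w$, with $c\varepsilon=c$ and $(cw)w'=c(ww')$.

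Let $\nu$ list the lengths of the environment words of $c$. Define $\llbracket t\rrbracket_c$ by expanding $t$, then replacing $x_i$ with the $i$-th environment word and $[w]$ with $cw$. We require $cw$ to have the head of $w$ and the environment $(\llbracket\arg_i(w)\rrbracket_c)_i$. The *branches* of $c$ are the words $\mathrm{br}_b(c)=\llbracket t_b(\varepsilon)\rrbracket_c$, so that $\mathrm{br}_b(cw)=\llbracket t_b(w)\rrbracket_c$. Letters occurring in the branches of $c$ are its *children*.

A system can be extended with new opaque letters and with new nodes having arbitrary heads and environments. The environment of a new node $c$ may mention the letters $cw$. Indeed, its lengths determine all spine actions, and the formulas above determine the rest.

A position in a branch or environment word of $cw$ is *open over $c$* if it comes from a bracketed name. Otherwise it is *inner*, and it carries a letter from the environment of $c$. For an open position, let $w'$ be the longest prefix of $w$ such that the position is open over $cw'$. Then

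$$\text{its letter is }cw'w''\text{ for some }|w''|\le d_0.\tag{1}$$

To see this, note that the position lies in the expansion of a right-hand side or argument, evaluated at $cw'$. That expansion has at most $d_0$ brackets, and each nonempty prefix of a bracketed name is bracketed before it.

*Levels.* The *label* of a node is its set of available actions together with its spine action. An opaque letter is its own label. Let $\approx_0$ relate all letters, and let $F_j$ be the free group on the classes of $\approx_j$. Put $x\approx_{j+1}y$ if the labels agree and, when $x,y$ are nodes with spine action $a$,

$$\mathrm{br}_b(x)\,\mathrm{br}_a(x)^{-1}=\mathrm{br}_b(y)\,\mathrm{br}_a(y)^{-1}\quad\text{in }F_j,\text{ for every }b.\tag{2}$$

These are decreasing equivalence relations. The *level* $\ell(x,y)$ is the supremum of the $j$ with $x\approx_jy$. We often use that $\ell(x,y)>\ell(x,z)$ implies $\ell(y,z)=\ell(x,z)$. A pair of finite positive level consists of nodes.

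To compare closed terms $t$ and $u$, add nonterminals $S,S'$ before computing $\mathcal A$ and $d_0$. Give both a rule to $\varepsilon$ on a new least action. On a second action, let $S$ lead to $t$ and $S'$ to $u$. Let $c_S,c_{S'}$ be nodes with these heads and empty environment words.

**Lemma 3.** *$L(t)=L(u)$ iff $\ell(c_S,c_{S'})=\infty$.*

*Proof.* It suffices to show that words $t,u$ over names have the same language iff $\llbracket t\rrbracket=\llbracket u\rrbracket$ in every $F_j$.

Assume equal languages, and use induction on $j$ and then on the norm. For $j=0$ the claim says that the norms agree. Otherwise let $t=wr$ and $u=w'r'$. The first letters have the same label, with spine action $a$ say, and $t_b(w)r$ and $t_b(w')r'$ have the same language for every $b$. The outer hypothesis gives (2) for the first letters. The inner hypothesis, for $b=a$, handles the remaining letters.

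Conversely, equality in all $F_j$ is a bisimulation. Cancel the first letters to obtain the derivatives by $a$, and multiply by (2) to obtain the derivatives by $b$. ∎

Let $x\approx_{j+1}y$ be nodes. For each $b$, remove from $\mathrm{br}_b(x)$ and $\mathrm{br}_a(x)$ their longest suffixes that agree modulo $\approx_j$, and do the same for $y$. Both sides of (2) are now reduced, so they agree letter by letter. The *$j$-matching* of $(x,y)$ pairs corresponding positions in the reduced words, and corresponding positions in each two removed suffixes.

**Lemma 4.**

1. *Matched positions carry $\approx_j$-related letters.*
2. *The matching depends only on $j$, on $y$, and on the lengths of the branches of $x$.*
3. *Let $x',y'$ have the same labels and branch lengths as $x,y$, and finite level $m$. Then some matched pair of positions carries, in $x'$ and $y'$, letters of level less than $m$.*

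*Proof.* The first two items hold by construction. If the third failed, (2) would hold for $x',y'$ in $F_m$. ∎

We shall simplify environments as follows. Fix $\kappa\ge0$ and some nodes $c$. Add a copy $c^\flat$ of each, in which every environment letter $\delta$ is replaced with a letter $\delta^\flat$ of one of three forms:

- an old letter $\approx_\kappa\delta$;
- a letter $c^\flat w$, for one of the copied nodes, with $cw\approx_\kappa\delta$;
- a new opaque letter, shared only with letters $\approx_\kappa\delta$.

Let $\pi$ fix old letters, send $c^\flat w$ to $cw$, and send each new opaque letter to a letter that it replaces.

**Lemma 5.** $\ell(\pi x,\pi y)\ge\min(\kappa,\ell(x,y))$.

*Proof.* Lengths are unchanged, so $\pi$ preserves the labels of nodes. It also preserves their branches modulo $\approx_\kappa$. A new opaque letter is $\approx_1$-related only to itself. By induction on $j\le\kappa$, the map $\pi$ preserves $\approx_j$. ∎

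## 5 Chains

A *$K$-chain of length $N$* consists of nodes $c,c'$ and $N$ pairs of letters with finite, strictly decreasing levels. Each member of the $i$-th pair must be of the form $cw$ or $c'w$ with $|w|\le Ki$. The environments of $c$ and $c'$ are arbitrary. This section shows that a long chain violates one of finitely many tests.

We use two theorems on free groups.

- **Guba [9].** Every system of equations in finitely many unknowns over a free group is equivalent to a finite subsystem.
- **Makanin [13].** The universal theory of a nonabelian free group of finite rank, with constants, is decidable.

The choice of the nonabelian free group is immaterial. Every finitely generated free group embeds in the one of rank two. Moreover, a free group retracts onto any nonabelian free factor, injectively on any prescribed finite set.

*Tests.* Fix heads for $c$ and $c'$. Let $\mathcal X$ contain their $2n$ variables, let $\Omega$ be the disjoint union of their sets of names, and let $G$ be the free group on $\mathcal X\cup\Omega$.

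A *policy* $\sigma$ assigns an available action to each name. It is *terminating* if expansion along $\sigma$ always ends. In that case $\mathcal X$ and the elements

$$[e]_\sigma=e\cdot t_{\sigma(e)}(e)^{-1}\qquad(e\in\Omega)$$

form a basis of $G$. Nodes $c,c'$ with length vector $\nu$ give a homomorphism $\llbracket\cdot\rrbracket$ on $G$, which sends $[e]_{\sigma_\nu}$ to the letter named $e$.

If $e,e'$ have the same actions and $\sigma(e)=\sigma(e')=a$, their *side equations* are

$$t_b(e)\,t_a(e)^{-1}=t_b(e')\,t_a(e')^{-1}.$$

We identify an equation $g=g'$ with the element $gg'^{-1}$.

A *test* consists of the two heads, a finite set $C\subseteq\Omega$, a policy $\sigma$ on $C$, a finite set $P$ of equations over $\mathcal X$ and $[C]_\sigma$, and a pair of names. A vector $\nu$ is *admissible* if $\sigma_\nu$ agrees with $\sigma$ on $C$, and $P$ holds in $\mathbb Z$ under $x\mapsto\nu_x$ and $[e]_\sigma\mapsto1$.

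A *violation* of the test is a system with nodes $c,c'$ such that:

- their environments contain only opaque letters and letters named in $C$;
- their length vector is admissible;
- $\llbracket P\rrbracket$ holds in the free group on letters;
- the pair of the test has finite level, called the level of the violation.

For admissible $\nu$ we define equivalences $\approx^\nu_j$ on names, taking brackets with respect to $\sigma_\nu$. Relation $\approx^\nu_0$ is total. We put $e\approx^\nu_{j+1}e'$ if the names have the same actions and spine action, and their side equations follow in free groups from $P$ and the equations $[f]=[f']$ for $f\approx^\nu_jf'$.

A test is *$j$-valid* if its pair is in $\approx_j^\nu$ for every admissible $\nu$. It is *valid* if it is $j$-valid for all $j$.

**Lemma 6.** *It is decidable whether a test is $j$-valid. Every violation of a $j$-valid test has level at least $j$.*

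*Proof.* In each implication, only the names occurring in $P$ or in the conclusion matter. Hence only names of computably bounded length are inspected. Norms are minima of linear forms, so Presburger arithmetic lists the restrictions of $\sigma_\nu$ to these names for admissible $\nu$. Makanin's algorithm decides each implication. In a violation, $\approx^\nu_j$ is contained in $\approx_j$, by induction on $j$. ∎

Say that $(K,N,\mathcal T)$ is a *cover* if $\mathcal T$ is a finite set of tests with the following property. Whenever some system has a $K$-chain of length $N$ with all levels below $k$, some test of $\mathcal T$ has a violation of level below $k$.

**Proposition 1.** *There is a recursively enumerable set of covers that contains, for every $K$, a cover $(K,N,\mathcal T)$ whose tests are all valid.*

*Proof.* A *limit chain* consists of two heads, a policy $\sigma$, sets $\Theta_1\subseteq\Theta_2\subseteq\cdots\subseteq G$, and pairs $(e_i,e_i')$ of names of length at most $Ki$. Writing $[e]$ for $[e]_\sigma$, we require the following.

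- **(L1)** On each finite set of names, $\sigma$ agrees with some $\sigma_\nu$.
- **(L2)** On each finite subset of $G$, the set $\Theta_i$ agrees with the kernel of a homomorphism to a free group that sends every $[e]$ into a fixed basis.
- **(L3)** If $[e][e']^{-1}\in\Theta_i$, then $e,e'$ have the same actions and the same value of $\sigma$, and their side equations are in $\Theta_{i+1}$.
- **(L4)** $[e_i][e_i']^{-1}\in\Theta_i$.

By (1) and (L1), the policy $\sigma$ is terminating. The conditions form a recursive set of propositional constraints on the values of $\sigma$, the memberships in $\Theta_i$ and the pairs. For (L1) we use Presburger arithmetic, and for (L2) Makanin's algorithm.

An actual chain with levels $k_1>\dots>k_N$ satisfies all constraints whose indices are at most $N$. Take $\sigma=\sigma_\nu$, and let $\Theta_i$ be the kernel of $G\to F_{k_i}$.

A test with the same heads *applies at $i$* if the following hold:

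- its policy agrees with $\sigma$ and its pair is $(e_{i+1},e'_{i+1})$;
- $P\subseteq\Theta_i$;
- $[f][f']^{-1}\notin\Theta_i$ for any distinct names $f,f'$ occurring in $P$.

Suppose that a test applies at $i<N$ to an actual chain, and put $\kappa=k_i$. Form copies $c^\flat,c'^\flat$ as follows. Replace an environment letter with the copy of a letter named in $P$, if it is $\approx_\kappa$-related to one. Replace the remaining classes with distinct new opaque letters. Then $P$ holds literally. By Lemma 5, the copied pair has level at most $k_{i+1}$, so we have a violation.

We enumerate the triples $(K,N,\mathcal T)$ for which finitely many constraints, with indices at most $N$, imply that some test of $\mathcal T$ applies at some $i<N$. These are covers. By propositional compactness, it remains to show that some valid test applies to each limit chain.

*Choosing the test.* Let $\Theta=\bigcup_i\Theta_i$, which is a normal subgroup by (L2). Write $e\simeq e'$ for $[e][e']^{-1}\in\Theta$. Choose homomorphisms $\varphi_q$ as in (L2) whose kernels agree with $\Theta$ on an increasing, exhaustive sequence of finite sets. For finite $C\subseteq\Omega$ put

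$$\mathrm{def}_q(C)=\operatorname{rank}\varphi_q\langle\mathcal X,[C]\rangle-|\varphi_q[C]|.$$

This number lies between $0$ and $2n$, because the subgroup retracts onto the free group on the basis elements $\varphi_q[C]$. It does not increase with $C$.

Pass to a subsequence on which $\mathrm{def}_q(C)$ is eventually constant for every $C$. Choose $C$ minimising the limit. Enlarge $C$ to contain all names bracketed in the expansions of its members.

Let $\Lambda$ be the image of $\langle\mathcal X,[C]\rangle$ in $G/\Theta$, and let $Y$ be the set of $\simeq$-classes that do not meet $C$. We claim that

$$G/\Theta=\Lambda*F(Y).\tag{3}$$

Let $Z$ be a finite set of representatives of classes in $Y$. For large $q$, minimality shows that the surjection

$$\varphi_q\langle\mathcal X,[C]\rangle*F(Z)\longrightarrow\varphi_q\langle\mathcal X,[C\cup Z]\rangle$$

is between free groups of the same finite rank. It is therefore an isomorphism. So a nontrivial reduced word of $\Lambda*F(Z)$ survives $\varphi_q$ for large $q$, which proves (3).

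Let $C_1\subseteq C$ represent the classes meeting $C$, and let $\Theta_0=\Theta\cap\langle\mathcal X,[C_1]\rangle$. By Guba's theorem, $\Theta_0$ is equivalent in free groups to a finite subset $P$. Choose $i$ with $P\subseteq\Theta_i$. The test formed by $C$, $\sigma|_C$, $P$ and $(e_{i+1},e_{i+1}')$ applies at $i$.

*Validity.* An admissible vector need not induce the policy $\sigma$ outside $C$. The following lemma, proved in Appendix A, shows that this does not matter.

**Lemma 7.** *Let $\nu$ be admissible. Then $\sigma_\nu$ is constant on $\simeq$-classes, and $\Theta$ is the normal closure of $\Theta_0$ and the equations $[e]_{\sigma_\nu}=[e']_{\sigma_\nu}$ for $e\simeq e'$.*

We show by induction on $j$ that $\simeq$ is contained in $\approx_j^\nu$. If $e\simeq e'$, their side equations for $\sigma_\nu$ are quotients of those for $\sigma$, so they lie in $\Theta$. By Lemma 7 and the induction hypothesis, they follow from $P$ and the identifications given by $\approx^\nu_j$. Hence $e\approx^\nu_{j+1}e'$. Since $e_{i+1}\simeq e_{i+1}'$, the test is valid. ∎

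## 6 Bounding the Level

A system is *rooted* if it has finitely many distinguished nodes $\rho$, called roots, whose environments contain only opaque letters and letters $\rho w$ with $|w|\le d_0$. By (1), every violation is rooted. Its roots are the letters $cw$ and $c'w$ with $w$ no longer than the longest name in the test.

Given positive integers $N_1,\dots,N_4$, define the following constants. Each $K_i$ depends only on the earlier $N_j$.

$$
\begin{aligned}
&K_1=d=d_0+2,\qquad R=N_1,\qquad E=d(R+2),\\
&K_2=3E,\qquad s=3EN_2,\qquad M=N_2+1+|\{w\in\mathcal A^*:|w|\le s\}|,\\
&K_3=\max(s,d(R+M)),\qquad B=K_3N_3,\\
&\tau_1=(R+1)(E+B+1),\qquad\tau=\tau_1+(R+1)(B+d\tau_1),\\
&D=2B+d\tau,\qquad K_4=D+d(\tau+1).
\end{aligned}
$$

**Proposition 2.** *From $N_1,\dots,N_4$ and $r$ one can compute a number $\Phi(r)$ with the following property. Let $k$ be finite, and suppose that for $i=1,\dots,4$ no system has a $K_i$-chain of length $N_i$ with all levels below $k$. If two roots of a system with at most $r$ roots have level $k$, then $k\le\Phi(r)$.*

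We assume these hypotheses for the rest of the section. All chains constructed below have levels below $k$.

*Stacks and moves.* A *stack* is a word $\rho w$. It denotes a node, and its *height* is its length. By (1), each child of a stack $S$ is opaque or is denoted by $S'w$ with $|w|<d$. Here $S'$ is the longest prefix of $S$ over which the position is open, or is empty if there is none. We say that the child *keeps* $S'$ and its prefixes.

Let $(x,y)$ have finite level $\ell\ge R+2$. A *move* passes to a pair of level less than $\ell$ in the $(\ell-R-1)$-matching of $(x,y)$. Such a pair exists by Lemma 4, and the level drops by at most $R+1$.

We shall derive a contradiction within a computably bounded number of moves. If the level falls below $R+2$ before that, then $k$ is bounded as required. We may therefore assume that moves are always possible.

*Guides.* A *guide* consists of a stack $T$, a finite set of stacks called *references*, and a number $m$ with $R\le m\le k$. Put $\kappa=m-R$. Let

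$$O_i=\{Tw:|w|\le d(i+1)\},$$

and let $U_i$ contain the letters reachable from references in at most $i$ child steps.

For a letter $\delta$ in the environment of $T$, take the least $i\le R$ such that $\delta$ is $\approx_{m-i}$-related to a member of $O_i\cup U_i$. Call $i$ the *stage* of $\delta$. Choose such a member, depending only on $i$ and the class, and call it the *witness* of $\delta$.

We now form a copy $T^\flat$. Letters are tagged in one of three ways, each with an *image* under $\flat$.

- An *open* letter $Tw$ has image $T^\flat w$. Members of $O_i$ are open.
- A *plain* letter is its own image. Members of $U_i$ are plain.
- An *inner* letter $\delta$, from the environment of $T$, has the image of its witness. If it has no witness, its image is a new opaque letter determined by its $\approx_\kappa$-class.

Children of plain letters are plain, and children of open letters are open or inner. Lemma 5 gives

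$$\ell(x,y)\ge\min(\kappa,\ell(x^\flat,y^\flat)).\tag{4}$$

The next lemma is a partial converse.

**Lemma 8.** *If each of $x,y$ is inner or in $O_0\cup U_0$, and $x\approx_my$, then $\ell(x^\flat,y^\flat)\ge\kappa$.*

*Proof.* Suppose not. For $i=0,\dots,R-1$ we construct letters $x_i\approx_{m-i}y_i$, each inner or in $O_i\cup U_i$. The numbers $\lambda_i=\ell(x_i^\flat,y_i^\flat)$ will be below $\kappa$ and strictly decreasing. Start with $x,y$.

Suppose that one of $x_i,y_i$ is inner and has no witness by stage $i$. Then the same holds for the other, and their images coincide, which is impossible. So we may replace inner letters with their witnesses. The two letters are not both plain, since $\lambda_i<m-i$. Say that $x_i$ is open.

If $y_i$ is open, record the pair $(x_i^\flat,y_i^\flat)$. If $y_i$ is plain, record $(x_i^\flat,x_i)$. This pair also has level $\lambda_i$, because $\ell(x_i,y_i)\ge\kappa$.

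Now apply Lemma 4(3) to the $(m-i-1)$-matching of $(x_i,y_i)$ and to their images. This yields the next two letters. The recorded pairs form a $K_1$-chain of length $R=N_1$ over $T$ and $T^\flat$, a contradiction. ∎

A pair of open or plain letters is *guided* if

$$\ell(x,y)<\kappa\qquad\text{and}\qquad\ell(x^\flat,y^\flat)\ge\ell(x,y)-R.$$

From a guided pair of level $\ell$ we make a *guided move*. Take the $(\ell-R-1)$-matching of the images. By Lemma 4(3), some matched positions carry, in $x$ and $y$, letters of level less than $\ell$. By (4), this level is at least $\ell-R-1$.

Any inner letter in the new pair has a witness. Otherwise both images would be the same opaque letter, and the level would be at least $\kappa$. Replace inner letters with their witnesses. This changes neither the level nor the images, and the resulting pair is guided.

If $y$ is plain, the matching just used is also that of $(x,y)$, by Lemma 4(2).

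*Windows.* A *lineage* is a sequence of stacks, each a child of the previous one. A lineage $x_0,\dots,x_{R+1}$ is *steady above $T$* if $x_0=Tw$ with $|w|<d$ and all later members keep $T$.

A *window above $T$* is a sequence of pairs $(x_i,y_i)$, for $i=0,\dots,R+1$, of strictly decreasing finite levels $\ell_i$. Its first components are steady above $T$. Moreover, $x_{i+1}$ is paired in the $(\ell_i-R-1)$-matching of $(x_i,y_i)$ with a letter $z$ of one of two forms:

- $z=y_{i+1}$ is a child of $y_i$; or
- $z$ is a child of $x_i$ that does not keep $T$, and $z\approx_{\ell_0}y_{i+1}$.

The *guide of the window* has stack $T$, references $y_0,\dots,y_{R+1}$, and $m=\ell_0$. We regard the $x_i$ as open and the $y_i$ as plain.

**Lemma 9.** *The last pair of a window is guided by the guide of the window.*

*Proof.* We show $\ell(x_i^\flat,y_i)\ge\ell_i-R$ by induction. Lemma 8 gives the case $i=0$.

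For the step, Lemma 4(2) shows that $(x_i^\flat,y_i)$ and $(x_i,y_i)$ have the same $(\ell_i-R-1)$-matching. Hence

$$\ell(x_{i+1}^\flat,z^\flat)\ge\ell_i-R-1\ge\ell_{i+1}-R.$$

In the first case of the definition, $z^\flat=y_{i+1}$. In the second, $z$ is inner and $\ell(z^\flat,y_{i+1})\ge\kappa$ by Lemma 8. This completes the induction. Finally, $\ell_{R+1}\le\ell_0-R-1<\kappa$. ∎

**Lemma 10.** *Let $h\ge1$. Suppose that no segment of a lineage $z_0,z_1,\dots$ is steady above a stack of height at least $h$. Then*

$$|z_t|\le\max\bigl(h,\ |z_0|-\lfloor t/(R+1)\rfloor\bigr)+E.$$

*Proof.* Suppose that $|z_t|\ge h+d-1$ and that $R+1$ more members exist. One of them fails to keep the prefix of $z_t$ of height $|z_t|-d+1$. The first such member is strictly lower than $z_t$. If instead $|z_t|<h+d-1$, the next member has height below $h+2d$.

We obtain times $0=t_0<t_1<\cdots$, at most $R+1$ apart, with $|z_{t_i}|\le\max(h+2d,|z_0|-i)$. Every time is at most $R$ steps after one of these. ∎

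The next lemma eliminates the steady side of a window.

**Lemma 11.** *From a window with second components $y_i$, one obtains a pair of smaller level whose members are of the form $S'w$, where $S'$ is a possibly empty prefix of some $y_i$ and $|w|\le B$. The number of moves is computably bounded in $r$ and the heights of the $y_i$.*

*Proof.* Call the given window number $0$. Round $j$ starts from the last pair of window $j$ and makes guided moves with its guide, whose stack we call $T_j$. We stop the round as soon as the pairs produced in it show one of the following.

- **(a)** A pair has two plain members. We return this pair.
- **(b)** The same open stack occurs twice, with plain partners $y$ and $y'$. We return $(y,y')$, whose level is that of the later occurrence.
- **(c)** There are $R+2$ consecutive pairs with exactly one open member, and these members are steady above an extension $T_{j+1}$ of $T_j$.

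In case (c) the pairs form a window, which we number $j+1$. Indeed, a plain partner is either a child of the previous partner or the witness of a child that does not keep $T_j$. Such a witness is equivalent to that child at a level above all the current ones.

*Each round is short.* Call $|w|$ the size of an open letter $T_jw$. The initial open member and all open witnesses have size at most $E$.

In a stretch of pairs with exactly one open member, the open members split into lineages. Each lineage starts at the beginning of the stretch or at a witness. By Lemma 10, the stretch and the moves entering and leaving it increase the largest size so far by at most $E+2d\le2E$.

Hence the $i$-th pair with two open members has sizes at most $3Ei$. These pairs form a $K_2$-chain, so there are fewer than $N_2$ of them. All sizes in the round are therefore at most $s$. By (b), the round has at most $M$ moves.

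*Plain letters stay near the initial references.* Every plain member in round $j$ descends from a reference of window $j$ by at most $R+M$ child steps. Thus a plain member $z$ has ancestors $z_0,z_1,\dots$, where $z_j$ is a reference of window $j$. Each step of this ancestry keeps a prefix and adds at most $K_3$ symbols.

Let $p$ be the least height kept in these steps, and consider the last step that keeps only height $p$. Of the letters that follow this step, the $i$-th has height at most $p+K_3i$. If there are at least two such letters, they all extend one stack $T^*$ of height $p+1$.

All of these letters except $z$ are references of consecutive windows, starting at window $j$ say. The open partner of the $i$-th reference extends $T_j$ by at most $si$ symbols. These references and their partners form a $K_3$-chain over $T^*$ and $T_j$. Hence $|z|\le p+K_3N_3=p+B$. Since $z$ shares its prefix of height $p$ with $z_0$, it has the required form.

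*There are few rounds.* All references now lie in a finite set of computable size. If there are too many rounds, two windows have the same $y_0,\dots,y_{R-1}$. Let $x_i$ and $x_i'$ be their first components. The pairs $(x_i,x_i')$ have the levels of the later window. They form a $K_1$-chain of length $R$ over the stacks of the two windows, a contradiction. So (a) or (b) eventually occurs. ∎

**Lemma 12.** *Let $H>D$. From a pair of level at most $k$ and heights at most $H$, one obtains a pair of smaller level and heights at most $H$. The number of moves is computably bounded in $r$ and $H$.*

*Proof.* Put $h=H-D$. Call a stack *upper* if it extends the prefix of height $h$ of one of the two initial stacks. Call a pair *tame* if each member is upper or has height at most $h+B$.

Make one move, which gives a tame pair. We then proceed in phases, each starting from a tame pair, and stop when both heights are at most $H$.

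If both members are upper, the phase consists of one move. The result is tame, and the larger height grows by at most $d$.

Otherwise the pair is $(u,v)$, where $u$ is upper, $|u|>H$ and $|v|\le h+B$. Make up to $\tau$ moves. Call a member *high* if it descends from $u$ through children that keep at least $h$ symbols, and *low* otherwise. High members are upper. Low members at time $t$ have height at most $h+B+dt$.

If some pair has two low members, we are done. If some pair has two high members, we end the phase there, with the larger height increased by at most $d\tau$. So assume that each pair has one high member $u_t$ and one low member $v_t$. The $u_t$ form a lineage.

*Case 1: a segment of the $u_t$ is steady above a stack of height at least $h$.* With the $v_t$, it forms a window. Lemma 11 gives a pair of heights at most $h+2B+d\tau=H$, and we are done.

*Case 2: there is no such segment.* Lemma 10 gives $|u_t|\le|u|-B-1$ for $t\ge\tau_1$. If $|v_t|\le h+B$ for some such $t$, we end the phase with the tame pair $(u_t,v_t)$.

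Otherwise, no $v_t$ with $t>\tau_1$ is a child of $u_{t-1}$, since a low child of a high member has height below $h+d$. Thus $v_{\tau_1},\dots,v_\tau$ is a lineage. It starts at height at most $h+B+d\tau_1$ and ends above $h+B\ge h+E$. By Lemma 10 and the choice of $\tau$, it has a steady segment.

This segment forms a window with the corresponding $u_t$. Lemma 11 gives a pair of heights less than $|u|$. Each member is upper or has height below $h+B$, so the pair is tame. We end the phase there. In both outcomes of Case 2, the larger height has decreased.

It remains to count the phases. The $i$-th phase that starts with two upper members has heights at most $H+id(\tau+1)$. The starting pairs of these phases form a $K_4$-chain over the two prefixes of height $h$. So there are fewer than $N_4$ such phases.

Every other phase finishes the construction, leads directly to one of those phases, or decreases the larger height. Hence the heights and the number of phases are computably bounded. ∎

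*Proof of Proposition 2.* Start with the two roots and apply Lemma 12 repeatedly, with $H=D+1$. The levels strictly decrease, so no pair of stacks can occur twice. There are computably many pairs of height at most $H$. The level must therefore fall below $R+2$ within a computable number of moves, each of which loses at most $R+1$. This bounds $k$. ∎

## 7 Decidability of Type Equivalence

**Theorem 1.** *Language equivalence of simple macro grammars is decidable.*

*Proof.* By Lemmas 2 and 3, we must decide whether $\ell(c_S,c_{S'})=\infty$.

Search for four covers $(K_i,N_i,\mathcal T_i)$ in the enumeration of Proposition 1, with the $K_i$ as in Section 6, such that all their tests are $(\Phi(r)+1)$-valid. Here $r\ge2$ bounds the number of roots needed for these tests. The condition is decidable by Lemma 6. The search terminates, since we can successively choose four covers consisting of valid tests.

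We claim that none of the tests found has a violation. Otherwise take a violation of least level $k$. By the definition of a cover, no system has a $K_i$-chain of length $N_i$ with all levels below $k$. Proposition 2 gives $k\le\Phi(r)$, whereas Lemma 6 gives $k>\Phi(r)$.

Consequently, there are no $K_i$-chains of length $N_i$ at all. The system generated by $c_S$ and $c_{S'}$ has two roots. By Proposition 2, their level is infinite iff it exceeds $\Phi(r)$, which is a finite computation. ∎

Together with Lemma 1, this gives the result on types.

**Theorem 2.** *Type equivalence is decidable for normed systems of context-free session types with first-order recursive operators, as defined in Section 3.*

**Corollary 1.** *Language equivalence of second-order simple grammars is decidable.*

*Proof.* These are real-time deterministic second-order pushdown automata with one state, accepting by empty store [16]. Represent a stack $X_1\cdots X_m$ by the term $X_1(\cdots X_m(\varepsilon)\cdots)$, and a stack of stacks by concatenation. Replacing the top symbol, duplicating the top stack and discarding the top stack are given, respectively, by the rules

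$$X(x)\xrightarrow{b}Y_1(\cdots Y_m(x)\cdots),\qquad X(x)\xrightarrow{b}X(x)X(x),\qquad X(x)\xrightarrow{b}\varepsilon.$$

Theorem 1 applies. ∎

Theorem 1 also contains two classical results, neither of which is used in its proof.

Equivalence of deterministic pushdown automata reduces to trace equivalence of deterministic first-order grammars [11]. These are simple macro grammars without concatenation. Giving each nonterminal a rule to $\varepsilon$ on a fresh action turns their traces into languages.

An HDT0L system with morphisms $h_b$ is represented by the rules

$$A(x_1,\dots,x_n)\xrightarrow{b}A(h_b(x_1),\dots,h_b(x_n)),$$

with one further rule that runs the axiom. The initial arguments spell the final morphism.

## 8 Related Work

*Session types.* Equivalence is decidable for context-free session types [1,17], for nested session types [6], and for higher-kinded context-free session types with monomorphic recursion [4]. Theorem 2 allows recursive operators and sequential composition together. Its algorithm, unlike that of [1], is not intended for implementation.

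*Pushdown automata.* Sénizergues [15] proved the first-order case. Our overall strategy follows Jančar's proof [11], from which we take equivalence levels, sequences of decreasing levels over a common tail, and a finite basis that certifies itself. Chains correspond to those sequences, and tests to that basis. Guides take the place of the balancing steps that go back to Sénizergues. The new ingredients are the rank argument and change of policy in Proposition 1, and the construction of Section 6.

*Words and groups.* Factoring by norm originates with Korenjak and Hopcroft [12]. Our letters are a group-valued counterpart of the unique factorisation of prefix codes [2]. Combining compactness of word equations with Makanin's algorithm is the method of Culik and Karhumäki for HDT0L systems [5]. Appendix A uses Howard's policy iteration [10].

*Higher-order grammars.* Macro grammars are due to Fischer [8], and deterministic top-down variants were studied for parsing [14]. The closest decidability result that we know is Stirling's, for a subclass of second-order simple grammars [16]. On the negative side, bisimilarity is undecidable for nondeterministic second-order pushdown automata [3], and tree equivalence is undecidable for deterministic schemes of order four [18].

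## 9 Conclusion and Future Work

We have decided language equivalence for simple macro grammars, and with it type equivalence for normed context-free session types with first-order recursive operators.

Removing normedness raises a further problem. An operator of the form $X\langle\bar\alpha\rangle\doteq u(\bar\alpha);X\langle h(\bar\alpha)\rangle$ generates a morphic sequence. Equivalence of unnormed types therefore includes equality of morphic sequences. That problem is decidable in the primitive case [7], and we do not know of a general solution.

Equivalence of arbitrary order-two schemes also remains open. Their function parameters may have several exits, whereas our factorisation relies on there being one. Finally, our algorithm searches for its own bounds, and determining the complexity of the problem is left for future work.

## A Proof of Lemma 7

We keep the notation of Proposition 1 and write $\equiv$ for equality modulo $\Theta$. A name is *old* if its class meets $C$, and *new* otherwise. A policy is *good* if it is terminating, is constant on classes, and agrees with $\sigma$ on old names. The policy $\sigma$ is good, by (L3). The lemma follows from two claims.

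**Claim 1.** *If $\beta$ is good, then $\Theta$ is the normal closure $\Theta'$ of $\Theta_0$ and the equations $[e]_\beta=[e']_\beta$ for $e\simeq e'$.*

*Proof.* We have

$$[e]_\beta=[e]_\sigma\,t_{\sigma(e)}(e)\,t_{\beta(e)}(e)^{-1},\tag{5}$$

so (L3) gives $\Theta'\subseteq\Theta$. Let $\widetilde\Lambda\le G$ be generated by $\mathcal X$ and the $[e]_\sigma$ with $e$ old. The subgroups $\Theta$ and $\Theta'$ agree on $\widetilde\Lambda$, since modulo $\Theta'$ every old bracket equals its representative in $[C_1]$.

A *prefixed word* is a product $gt$, with $g\in\widetilde\Lambda$ and $t$ a positive word over variables and names. Its *weight* is the number of new names bracketed in the $\beta$-expansion of $t$.

By expanding leading old names, we can write a prefixed word either as an element of $\widetilde\Lambda$ or as $g\,e\,r$, with $e$ new and $r$ positive. This preserves the weight. In the free product (3), the normal form of $g\,e\,r$ starts with $g$ and the class of $e$, and it contains only positive powers of elements of $Y$.

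Say that two prefixed words $g\,e\,r$ and $g'e'r'$ are *reducible* if $g\equiv g'$ and $e\simeq e'$. With $b=\beta(e)$, their *reduct* is the pair $(t_b(e)r,\ t_b(e')r')$. Reduction decreases the weights. It removes prefixes $g[e]_\beta$ and $g'[e']_\beta$ that are equal modulo $\Theta'$.

*Step 1: if prefixed words satisfy $t\equiv u$, then $t=u$ modulo $\Theta'$.* By (3), either both lie in $\widetilde\Lambda$ or they are reducible. Use induction on the weight.

*Step 2: if prefixed words satisfy $t^{-1}u\equiv t'^{-1}u'$, then this equation holds modulo $\Theta'$.* Reduction does not change $t^{-1}u$ modulo $\Theta'$, so assume that neither pair is reducible. Then no element of $Y$ cancels in either product. Comparing normal forms gives $t'\equiv gt$ for some $g\in\widetilde\Lambda$, and hence $u'\equiv gu$. Apply Step 1 to both equations.

Finally, let $e\simeq e'$, and put $a=\sigma(e)$ and $b=\beta(e)$. Their side equation for $b$ can be written

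$$t_b(e')^{-1}t_b(e)\equiv t_a(e')^{-1}t_a(e).$$

By Step 2, it holds modulo $\Theta'$. By (5), so does $[e]_\sigma=[e']_\sigma$. These equations and $\Theta_0$ normally generate $\Theta$, by (3). ∎

**Claim 2.** *If $\nu$ is admissible, then $\sigma_\nu$ is good.*

*Proof.* For a good policy $\beta$, define a homomorphism $V_\beta:G\to\mathbb Z$ by $x\mapsto\nu_x$ and $[e]_\beta\mapsto1$. On positive words it gives the cost of the path chosen by $\beta$, so it is at least the norm.

By admissibility, $V_\beta$ vanishes on $P$. Since $\mathbb Z$ is a free group, it vanishes on $\Theta_0$. By Claim 1, it vanishes on $\Theta$.

Let $\beta'(e)$ be the least action $b$ minimising $V_\beta(t_b(e))$. As $V_\beta$ respects the side equations, $\beta'$ is constant on classes.

For $e\in C$, the expansion of $t_{\sigma(e)}(e)$ uses only names of $C$. On these names $\beta=\sigma=\sigma_\nu$, so $V_\beta$ equals the norm on this word. It follows that $\beta'(e)=\sigma(e)$. Hence $\beta'$ agrees with $\sigma$ on all old names.

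Moreover, $V_\beta(e)\ge1+V_\beta(t_{\beta'(e)}(e))$ for every $e$. By induction on $V_\beta(e)$, the policy $\beta'$ terminates and

$$V_{\beta'}(e)\le1+\min_bV_\beta(t_b(e))\le V_\beta(e).$$

In particular, $\beta'$ is good.

Iterate this construction from $\sigma$. The values on names are nonincreasing natural numbers, so they converge pointwise to a homomorphism $V$ that vanishes on $\Theta$. It satisfies $V(e)\le1+\min_bV(t_b(e))$. By induction on the norm, $V(e)\le\|e\|_\nu$, and so $V$ is the norm.

Thus the norm respects the side equations, and $\sigma_\nu$ is constant on classes. It agrees with $\sigma$ on $C$ by admissibility, and therefore on all old names. It is terminating, so it is good. ∎
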